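# Smooth proper 1-Calabi-Yau categories and pairs of 1-spherical objects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over an algebraically closed field of characteristic zero, every smooth and proper dg category whose Serre functor is the shift by one is a finite product of derived categories of elliptic curves. No t-structure, stability condition or embedding into the derived category of a variety is assumed. The proof constructs a pair of 1-spherical objects by studying unbounded modules after reduction to a finite field.

## Introduction

### 0.1. Main results

A proper dg category $\operatorname{Perf}(A)$ is called *1-Calabi-Yau* if $A^*\simeq A[1]$ as bimodules. An object $X$ of such a category is *1-spherical* if $\operatorname{Hom}^*(X,X)$ is one-dimensional in degrees $0$ and $1$ and zero otherwise. An *$n$-pair* consists of two 1-spherical objects $X,Y$ such that $\operatorname{Hom}^*(X,Y)$ is $n$-dimensional and lies in degree $0$.

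Once such a pair is given, one can find a curve. Lekili and Perutz [LP] identified 1-pairs with Weierstrass cubics. Polishchuk [P] described $n$-pairs by spherical orders over stacky curves. Other reconstruction results begin with a different kind of additional structure: van Roosmalen [R] classified abelian 1-Calabi-Yau categories, and Sung [S] reconstructed curves from stability conditions.

This leaves the question of whether additional structure is needed at all. Kuznetsov [Ku, Sec. 5] asked for a classification of admissible Calabi-Yau subcategories of dimensions $0$ and $1$. Brav, Gao and Wang [BGW] recently settled dimension $0$ for all smooth proper categories in characteristic zero. We do the same in dimension $1$.

**Theorem A.** *Let $k$ be an algebraically closed field of characteristic zero, and let $A\neq 0$ be a smooth and proper dg algebra over $k$ with $A^*\simeq A[1]$ as bimodules. Then there are elliptic curves $E_1,\ldots,E_r$ over $k$ and a quasi-equivalence*
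$$\operatorname{Perf}(A)\simeq D^b(E_1)\times\cdots\times D^b(E_r).$$

The hypotheses do not supply even one nonzero object without negative self-extensions. Fukaya categories of surfaces show what has to be excluded. Punctured surfaces give $\mathbb Z$-graded proper examples that are not smooth. Closed surfaces of higher genus give smooth proper examples that are not $\mathbb Z$-graded. Thus Theorem A contains an algebraic version of the fact that a closed oriented surface with a line field is a torus. We prove this version over a finite field.

**Definition 0.1.1.** A dg algebra $A$ over a finite field $\mathbb F$ of characteristic $p>3$ is *good* if

(a) $A$ is smooth and proper, and $A^*\simeq A[1]$ as bimodules;

(b) $HH_i(A)=0$ for $|i|>1$, and $\dim HH_{\pm1}(A)=1$;

(c) the $W(\mathbb F)$-module $TP_0(A)\oplus TP_1(A)$ has rank $\dim HH_*(A)$.

Here $TP$ is periodic topological cyclic homology. These conditions persist under finite extensions of $\mathbb F$. We say that a dg module $M$ has *finite width* if $\sup_n\dim H^n(M)<\infty$.

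**Theorem B.** *Every module of finite width over a good dg algebra is a direct sum of perfect modules.*

We use Theorem B to construct a 1-pair. Thus the simplest of the moduli spaces considered in [LP] and [P] contains all connected smooth proper examples.

**Corollary C.** *In the setting of Theorem A, assume that $HH^0(A)=k$. Then $\operatorname{Perf}(A)$ is split generated by a 1-pair, corresponding to a point of $\mathcal M_\infty(\mathrm{sph},1)\simeq\mathbb A^2$ with nonzero discriminant. In particular, every connected admissible 1-Calabi-Yau subcategory in the derived category of a smooth projective variety over $k$ is the derived category of an elliptic curve.*

### 0.2. Organization of the paper

One can think of modules of finite width as possibly infinite graded curves on a surface, as in [HKK]. This picture explains our terminology, but no proof relies on it.

In Section 1 we encode such modules by bi-infinite words and define their germs at the two ends of the degree axis. This is close to the use of Calkin algebras in [E]. The Calabi-Yau structure gives a trace on germs. The trace of the identity at one end is the *flux* of the module.

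In Section 2 we show that nilpotent germs have trace zero. This is an analog of the trace vanishing theorem of [BGW], and it also uses the cyclotomic Frobenius.

Sections 3 and 4 prove that the flux is always zero. Assuming the contrary, we construct in Section 3 a periodic module without self-crossings. We minimize as in Aubry-Mather theory [Mat], and then combine an estimate of Bressaud and Quas [BQ] with a halving of periods of the kind used in [HLMXZ].

In Section 4 we cut along this module. We show that the resulting category is generated by finitely many non-crossing arcs, up to an orthogonal summand. The argument is modeled on the construction of nested cuts in [DD]. Counting the degrees of morphisms between these arcs gives a contradiction.

In Section 5 we deduce the main results. As in [P], the theorem of Small and Warfield is used to find a function field.

*Conventions.* Modules are right dg modules, and $\operatorname{Hom}^n(M,N)=\operatorname{Hom}(M,N[n])$ is computed in the derived category. A morphism is *bijective in degree $n$* if it induces a bijection on $H^n$. In Sections 1–4, $A$ is a cofibrant good dg algebra over $\mathbb F$. The letter $c$ denotes a sufficiently large even constant depending only on $A$. The letter $C$ denotes a constant whose value may change from line to line.

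## 1. Modules of finite width

### 1.1. Words

Let $\mathcal W\subset D(A)$ be the thick subcategory of modules of finite width. Since $A$ is smooth and proper, the perfect modules are exactly those with finite-dimensional total cohomology.

By [TV, Sec. 2], $A$ is a homotopy retract of a finite cell algebra. So we have a dg algebra $\tilde A=\mathbb F\langle x_1,\ldots,x_q\rangle$ with $dx_i\in\mathbb F\langle x_1,\ldots,x_{i-1}\rangle$, and homomorphisms $\iota:A\to\tilde A$, $\rho:\tilde A\to A$ with $\rho\iota$ homotopic to the identity.

**Definition 1.1.1.** A *word* is a dg $\tilde A$-module $V$ with $V^n=\mathbb F^{w_n}$, whose *width* $\sup_n w_n$ is finite. It is *minimal* if its differential is zero. Its *block* on an interval $I\subset\mathbb Z$ consists of the spaces $V^n$, $n\in I$, and the matrices of $d$ and of the $x_i$ between them.

The relations of $\tilde A$ involve only blocks of bounded length. Hence two words that agree on an interval of length $c$ can be spliced. Words of width at most $w$ form a compact space, where convergence means eventual agreement on each finite interval. Even shifts act by translation, and periods of words are always understood to be even.

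We use the same letter for a word $V$ and for the $A$-module $\iota^*V$. A *model* of $M\in\mathcal W$ is a minimal word quasi-isomorphic to $\rho^*M$. Models exist by homotopy transfer, since $\tilde A$ is cofibrant. A module given by a periodic word has a model with the same period: perform the transfer over a graded field of Laurent polynomials. A morphism of modules gives a morphism of their models in $D(\tilde A)$.

### 1.2. Germs and duality

For words $M,N$, the bimodule $\operatorname{Hom}_{\mathbb F}(M,N)$ contains the bimodule $N\otimes M^*$ of maps of finite rank. The quotient is the direct sum of the germs of linear maps at $+\infty$ and at $-\infty$. Taking Hochschild cohomology of $A$ with these coefficients, we get an exact sequence
$$\cdots\to\operatorname{Hom}^n_c(M,N)\to\operatorname{Hom}^n(M,N)\to\operatorname{Hom}^n_+(M,N)\oplus\operatorname{Hom}^n_-(M,N)\xrightarrow{\ \partial\ }\operatorname{Hom}^{n+1}_c(M,N)\to\cdots\tag{1.2.1}$$

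By smoothness, $\operatorname{Hom}^*_c(M,N)=H^*(N\otimes^L_A R\operatorname{Hom}_A(M,A))$. Thus the sequence depends only on the modules, and its third term is the morphism space in $\mathcal W/\operatorname{Perf}(A)$. We call elements of $\operatorname{Hom}_\pm$ *germs*. They are morphisms in two triangulated categories receiving exact functors from $\mathcal W$. We write $\partial_\pm$ for the components of $\partial$.

The Calabi-Yau structure is a class in $HH_1(A)$ whose cap product gives isomorphisms $HH^n(A,-)\simeq HH_{1-n}(A,-)$. Composing with the supertrace gives a functional
$$\operatorname{tr}:\operatorname{Hom}^1_c(M,M)\to\mathbb F.$$
Since the dual of $N\otimes M^*$ is $\operatorname{Hom}_{\mathbb F}(N,M)$, the pairing $\operatorname{tr}(gf)$ induces an isomorphism
$$\operatorname{Hom}^{1-n}(N,M)\simeq\operatorname{Hom}^n_c(M,N)^*.\tag{1.2.2}$$

For perfect modules, $\operatorname{tr}$ is the Serre trace. Every class in $\operatorname{Hom}_c$ factors through a perfect module. Hence $\operatorname{tr}$ is the composition of the Hochschild trace with a functional on $HH_{-1}(A)$.

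For $f\in\operatorname{End}_+(M)\times\operatorname{End}_-(M)$ put $\tau(f)=\operatorname{tr}(\partial f)$, and let $\tau_\pm$ be the components of $\tau$. Equivalently, $\tau$ is the composition
$$\operatorname{End}_+(M)\times\operatorname{End}_-(M)\to HH_0(\mathcal W/\operatorname{Perf}(A))\to HH_{-1}(A)\to\mathbb F,\tag{1.2.3}$$
where the middle arrow is the boundary map. In particular, $\tau$ vanishes on graded commutators. From (1.2.1) and (1.2.2) we get an extension criterion:

**(E)** A pair of germs $f$ of degree $n$ from $M$ to $N$ comes from a morphism if and only if $\tau(gf)=0$ for all $g\in\operatorname{Hom}^{-n}(N,M)$.

**Definition 1.2.1.** The *flux* of $M\in\mathcal W$ is $\nu(M)=\tau_+(\mathrm{id}_M)=-\tau_-(\mathrm{id}_M)\in\mathbb F$.

By (1.2.3), the flux is additive in exact triangles.

### 1.3. Locality

Fix a finite semi-free bimodule $\mathcal K$ of which $A$ is a homotopy retract. A *cochain* from a word $V$ to a word $V'$ is an element of $\operatorname{Hom}_{A^e}(\mathcal K,\operatorname{Hom}_{\mathbb F}(V,V'))$. It is a finite tuple of homogeneous linear maps. Their restrictions to $V^n$ form the part of the cochain at position $n$.

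The sequence (1.2.1) is a direct summand of the analogous sequence for cochains. The differential, the projector onto this summand, composition, the action on cohomology and the trace are given by fixed finite formulas. Hence these operations are local: at each position they use only the data within a bounded distance. Since $\partial_+$ is computed by truncating a cocycle and applying the differential, we obtain the following.

**(L1)** The number $\tau_+(f)$ can be computed on any interval of length $c$ sufficiently far to the right. The flux of a word is determined by any block of length $c$, together with the parity of its position.

**(L2)** If $X$ is perfect with cohomology in $[0,r]$, then $\dim\operatorname{Hom}^n(X,V)$ depends only on the block of $V$ on $[n-c,n+r+c]$. A morphism bijective in these degrees induces a bijection on $\operatorname{Hom}^n(X,-)$.

For the last assertion, apply the first to a model of the cone and enlarge $c$.

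**Lemma 1.3.1.** *(i) A composition of $c$ morphisms that vanish on cohomology is zero. The same holds for germs.*

*(ii) If $H^n(M)=0$ on an interval of length $c$, then $\nu(M)=0$, and $M$ is the sum of two modules with cohomology on the two sides of the interval.*

*(iii) Every element of $\operatorname{End}(M)$ or $\operatorname{End}_\pm(M)$ has an idempotent power. In particular, an endomorphism of an indecomposable module is nilpotent or invertible.*

*Proof.* (i) Let $J$ be the cone of $A\otimes A\to A$. Each map $J^{\otimes_A i}\to J^{\otimes_A(i+1)}$ vanishes on cohomology. Since $A$ is a perfect bimodule, $A\to J^{\otimes_A c}$ is zero for large $c$. A class in $HH^*(A,Q)$ that vanishes in $H^*(Q)$ factors through $A\to J$. So a cup product of $c$ such classes is zero.

(ii) Apply (L1) to a model, and note that no generator of $\tilde A$ acts across the interval.

(iii) The operators $H^n(f)$ have bounded size over a finite field. So $f^{2N}-f^N$ vanishes on cohomology for some $N>0$. By (i), the ring $\mathbb F[f]$ is finite. ∎

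A cocycle $x$ *can be cut at $a$ with margin $C$* if, after applying the projector to $x$, there is a cocycle that vanishes to the left of $a-C$ and equals $x$ to the right of $a+C$.

**Lemma 1.3.2.** *Consider a compact set of triples $(V,V',x)$, where $V,V'$ are words of width at most $w$ and $x$ is a cocycle with $\partial_+x=0$. Then all these cocycles can be cut at $0$ with a common margin.*

*Proof.* Let $x'$ be the restriction of the projected cocycle to positive positions. By assumption, $dx'=dz$ with $z$ finitely supported, and $x'-z$ is the required cocycle. The same $z$ works for all nearby triples. Now use compactness. ∎

**Lemma 1.3.3.** *Let $V,V'$ be minimal words of width at most $w$. Suppose $x\in\operatorname{Hom}_c(V,V')$ is represented by a cocycle supported on an interval $I$. Then $x$ comes from $\operatorname{Hom}(V,X)$ for a morphism $X\to V'$, where $H^*(X)$ lies within distance $C$ of $I$ and has dimension at most $C(|I|+1)$. Here $C$ depends only on $A$ and $w$.*

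*Proof.* Let $\mathcal K^!$ be the bimodule dual of $\mathcal K$. Finitely supported cochains form the complex $(V'\otimes_A\mathcal K^!)\otimes_AV^*$. The module $V'\otimes_A\mathcal K^!$ is semi-free, with finitely many layers, each generated by a shift of $V'$.

Take the generators near $I$, enlarging the interval by a bounded amount from one layer to the next. They span a finite semi-free submodule $X_0$ such that $X_0\otimes_AV^*$ contains our cocycle. The map $\mathcal K^!\to A^!\simeq A[-1]$ gives the required morphism from $X=X_0[1]$ to $V'$. ∎

### 1.4. Switching between words

A morphism $f:V\to V'$ in $D(\tilde A)$ is represented by a chain map $f_0$ and homotopies $f_1,\ldots,f_q$, one for each generator. The condition on these data is that the resulting block triangular operators make $V'\oplus V[1]$ a word. This condition is local.

**Lemma 1.4.1.** *Let $f:V\to V'$ be a morphism of minimal words, bijective in degrees $[a-c,a+c]$. Then there is a minimal word $U$ equal to $V$ to the left of this interval and to $V'$ to the right of it. It can be chosen together with either of the following:*

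*(i) a morphism $U\to V'$ equal to $f$ on the left and to the identity on the right;*

*(ii) a morphism $V\to U$ equal to the identity on the left and to $f$ on the right.*

*In both cases the morphism is bijective on the interval. The same holds with left and right interchanged.*

*Proof.* We treat (ii); the other cases are identical. Define the spaces $U^n$ and the maps $u_0,\ldots,u_q$ using $V$ and the identity for $n\le a$, and using $V'$ and $f$ for $n>a$. Set components crossing $a$ equal to zero.

The off-diagonal entry of the relation for $x_i$ on the cone expresses $x_i^Uu_0$ in terms of the given data and the operators $x_j^U$, $j<i$. Since $u_0$ is bijective near $a$, we can solve successively for the $x_i^U$ there. Outside a bounded neighborhood of $a$, the solutions are $x_i^V$ or $x_i^{V'}$.

It remains to check the diagonal entry. By the relations for $x_j$, $j<i$, the defect of the relation for $x_i$ commutes with the differential of the cone. Thus its only possibly nonzero entry $\Delta:U\to U$ satisfies $\Delta u_0=0$. Hence it vanishes near $a$. Elsewhere it vanishes because $V$ and $V'$ are words. ∎

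**Corollary 1.4.2.** *Suppose a morphism $N\to M$ or $M\to N$ is bijective in degrees $\ge a$. Then a model of $N$ can be changed in degrees $\ge a$ to a model that agrees with a given model of $M$ in degrees $>a+2c$. The same holds at $-\infty$.* ∎

## 2. Traces of nilpotent germs

### 2.1. The Frobenius argument

**Proposition 2.1.1.** *If $f\in\operatorname{End}_+(M)\times\operatorname{End}_-(M)$ is nilpotent, then $\tau(f)=0$.*

*Proof.* **Step 1.** Put $Y=THH(A)$ and $W=W(\mathbb F)$. Recall from [NS, Sec. IV.4] that
$$THH_*(\mathbb F)=\mathbb F[u],\qquad TC^-_*(\mathbb F)=W[u,v]/(uv-p),\qquad TP_*(\mathbb F)=W[v^{\pm1}].$$
Here $u$ and $v$ have homological degrees $2$ and $-2$. Up to units, the Frobenius $\varphi:TC^-\to TP$ sends $u$ to $v^{-1}$ and $v$ to $pv$.

We have $Y/u=HH(A)$. So the rank of $\pi_*Y$ over $\mathbb F[u]$ is at most $\dim HH_*(A)$, with equality only if $\pi_*Y$ is free. In the free case, a nonzero differential in the Tate spectral sequence would lower the rank. Thus condition (c) forces both freeness and degeneration.

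It follows that $TC^-_*(A)$ is free over $TC^-_*(\mathbb F)$ on lifts of a basis of $HH_*(A)$. Let $a,b$ be the generators of degrees $-1,1$. Set
$$H_0=TC^-_{-1}(A)=TP_{-1}(A)=Wa\oplus Wvb,\qquad H_1=Wpa\oplus Wvb,\qquad H_{i+2}=pH_i.$$
By [NS, Lem. IV.4.12], $Y^{hC_{p^j}}=TC^-(A)/p^jv$ and $Y^{tC_{p^j}}=TP(A)/p^j$. Hence
$$\pi_{-1}Y^{hC_{p^j}}=H_0/H_{2j+1},\qquad \pi_{-1}Y^{tC_{p^j}}=H_0/H_{2j}.$$

For smooth proper $A$, the Frobenius induces an equivalence $Y[u^{-1}]\simeq Y^{tC_p}$; see [Ma, Sec. 2]. By Nakayama's lemma, $\varphi(a)$ and $v\varphi(b)$ form a basis of $H_0$. Therefore $\varphi(H_1)=H_2$, and $\varphi(H_0)$ has colength one in $H_0$.

**Step 2.** The element $f$ defines a functor $\operatorname{Perf}(\mathbb F[x])\to\mathcal W/\operatorname{Perf}(A)$, up to idempotent completion. We have $TR_0^{j+1}(\mathbb F[x])=W_{j+1}(\mathbb F[x])$ by [HM], and the Teichmüller elements satisfy $F[x]=[x^p]$.

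Apply our functor to the elements $[x]$, and then the boundary map of the localization sequence of cyclotomic spectra [BM]. We get classes $\xi_j\in\pi_{-1}Y^{hC_{p^j}}$ with $\operatorname{can}(\xi_{j+1})=\varphi(\xi_j)$. Lift them to $H_0$. Then
$$\xi_{j+1}\equiv\varphi(\xi_j)\pmod{H_{2j+2}}.$$
Choose $r$ with $f^{p^r}=0$. Since $F^r[x]=[x^{p^r}]$, the restriction of $\xi_{j+r}$ to $C_{p^j}$ vanishes. In other words,
$$\xi_{j+r}\in H_{2j+1}\qquad\text{for all }j\ge0.\tag{2.1.1}$$

By (1.2.3), it suffices to show that $\xi_0$ vanishes in $HH_{-1}(A)=H_0/H_1$. Suppose it does not.

If $\varphi(a)\notin H_1$, then $\varphi$ is bijective on $H_0/H_1$. So no $\xi_j$ lies in $H_1$, contradicting (2.1.1).

If $\varphi(a)\in H_1$, then $\varphi(H_i)=H_{i+1}$ for all $i$. By induction, $\xi_j\in H_j\setminus H_{j+1}$. This contradicts (2.1.1) for $j=r$. ∎

### 2.2. Counting ends

Let $Q(M)=Q_+(M)\times Q_-(M)$ be the quotient of $\operatorname{End}_+(M)\times\operatorname{End}_-(M)$ by the kernel of the form $\tau(fg)$. Let $I(M)\subset Q(M)$ be the image of $\operatorname{End}(M)$. By (E), the subalgebra $I(M)$ is its own orthogonal.

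**Definition 2.2.1.** A *strand* is an indecomposable module of nonzero flux whose endomorphism ring has residue field $\mathbb F$.

**Lemma 2.2.2.** *(i) The algebra $Q(M)$ is finite-dimensional and semisimple.*

*(ii) Suppose $Q(M)$ is a product of matrix algebras over $\mathbb F$. Then each primitive idempotent $e\in I(M)$ has total rank $2$, and $eI(M)e$ has residue field $\mathbb F$.*

*(iii) If $M$ is a strand, then $Q_\pm(M)=\mathbb F$ and the rings $\operatorname{End}_\pm(M)$ are local.*

*Proof.* (i) By (L1), the form $\tau_+(fg)$ on any finite set of germs can be computed on a single interval of bounded length. So it has finite rank, and the same holds for $\tau_-$.

Let $f$ represent a nilpotent element of $Q(M)$. An idempotent power $e$ of $f$ lies in the kernel of the form, and $f(1-e)$ is nilpotent. Thus $\tau(f)=0$ by Proposition 2.1.1. Since the form on $Q(M)$ is nondegenerate, its Jacobson radical is zero.

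(ii) Write $eQ(M)e=\prod\operatorname{Mat}_{r_i}(\mathbb F)$, and let $d$ be the degree of the residue field of $eI(M)e$. The radical of this local algebra is strictly triangular for flags with steps of dimension $d$. Hence
$$\tfrac12\sum r_i^2=\dim eI(M)e\le d+\tfrac12\sum(r_i^2-dr_i).$$
So $\sum r_i\le2$. Equality holds because $\sum r_i^2$ is even and positive. If $d=2$, then $eI(M)e$ is a quadratic subfield of $\operatorname{Mat}_2(\mathbb F)$. Such a subfield is not isotropic for the trace form.

(iii) Apply (ii) over a finite extension that splits $Q(M)$; the algebra $I(M)$ remains local. Both $Q_\pm(M)$ are nonzero, so both equal $\mathbb F$. If $f$ lies in the kernel of $\operatorname{End}_+(M)\to\mathbb F$, then $(f,0)$ extends to an endomorphism by (E). This endomorphism is not invertible, so $f$ is nilpotent. The same argument applies at $-\infty$. ∎

## 3. A periodic module without self-crossings

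In Sections 3 and 4 we assume, aiming at a contradiction, that some module in $\mathcal W$ has nonzero flux.

### 3.1. Words of minimal density

Consider the graph whose vertices and edges are blocks of minimal words, of lengths $c$ and $c+2$, starting at even positions and taken up to translation. Minimal words give bi-infinite paths, and closed paths give periodic words. The flux is constant along a path. By the pigeonhole principle, there is a periodic word of nonzero flux.

The *density* of a periodic word is the mean value of $\dim H^n$. Let $\lambda(\mathbb F)$ be the infimum of the densities of periodic words of nonzero flux. By Lemma 1.3.1(ii), it is at least $1/c$, and the same bound holds over finite extensions. After extending $\mathbb F$, we can therefore assume that
$$\lambda:=\lambda(\mathbb F)<2\lambda(\mathbb F')\qquad\text{for all finite extensions }\mathbb F'/\mathbb F.\tag{3.1.1}$$

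**Lemma 3.1.1.** *The infimum $\lambda$ is attained. The periodic minimal words of nonzero flux and density $\lambda$ have uniformly bounded width.*

*Proof.* Call a vertex *narrow* if the mean dimension of its spaces is at most $\lambda+1$. There are finitely many narrow vertices. Every closed path decomposes into closed paths that visit each narrow vertex at most once. Among the latter, those of density at most $\lambda+\frac12$ have bounded length and bounded total dimension, so there are finitely many of them. Hence the infimum is attained. A closed path attaining it decomposes into closed paths of density $\lambda$ from this finite set. ∎

Fix the flux $\nu_0\ne0$ of one such word and a bound $w$ for the widths. Let $\Sigma$ be the closure of the set of periodic minimal words of flux $\nu_0$ and density $\lambda$. It is compact.

**Lemma 3.1.2.** *Every word in $\Sigma$ is a strand.*

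*Proof.* By removing closed subpaths, we see that a module $N$ of nonzero flux over $\mathbb F'$ satisfies
$$\sum_{n\in I}\dim H^n(N)\ge\lambda(\mathbb F')|I|-O(1).\tag{3.1.2}$$
The error depends only on $\mathbb F'$ and the width. Apply this to the complement of $I$ in a long period of a word of density $\lambda$. We get
$$\sum_{n\in I}\dim V^n\le\lambda|I|+O(1)\qquad\text{for }V\in\Sigma.\tag{3.1.3}$$

Suppose $V=N\oplus N'$ with $\nu(N)\ne0$ and $N'\neq0$. The two estimates show that $N'$ is perfect. So the projector onto $N'$ is represented by a finitely supported cocycle.

Transfer this cocycle to a periodic word in $\Sigma$ agreeing with $V$ on a long interval, and add up its translates by a large multiple of the period. An idempotent power of the resulting endomorphism splits off a summand of positive density. This summand has flux zero by Lemma 1.3.1(ii). Its complement contradicts (3.1.2). Thus $V$ is indecomposable.

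If the residue field $\mathbb F'$ of $\operatorname{End}(V)$ were larger than $\mathbb F$, then $V\otimes\mathbb F'$ would be a sum of at least two conjugate modules. Their fluxes are conjugate and add up to $\nu_0$, so they are nonzero. The estimates would give $\lambda\ge2\lambda(\mathbb F')$, contradicting (3.1.1). ∎

**Lemma 3.1.3.** *There is a constant $C$ with the following property. For $M\in\Sigma$ and $j\in\mathbb Z$, a cocycle $x:M\to M[j]$ can be cut with margin $C$ at every degree in which it is not bijective.*

*Proof.* Consider triples $(V,V',x)$ with $V\in\Sigma$ and $V'\in\Sigma\cup\Sigma[1]$, where $x$ is not bijective in degree $0$ or in degree $1$. They form a compact set. Since $V$ and $V'$ are indecomposable, $gx$ is nilpotent for every $g:V'\to V$. Hence $\tau_+(gx)=0$, and $\partial_+x=0$ by (1.2.2). Now apply Lemma 1.3.2 and translate. ∎

### 3.2. Higher minimizers

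For $r\ge1$, let $\mathcal X_r$ be the finite set of isomorphism classes of perfect modules with cohomology in $[0,r]$ and of total dimension at most $r^2$. Set
$$\gamma_0^n(V)=\dim H^n(V),\qquad \gamma_r^n(V)=\sum_{X\in\mathcal X_r}\dim\operatorname{Hom}^n(X,V).$$
An *$r$-minimizer* is a periodic minimal word of flux $\nu_0$ for which the mean of the vector $(\gamma_0^n,\ldots,\gamma_r^n)$ is lexicographically minimal. It lies in $\Sigma$. We can replace it by a model of the same module without changing the period.

Form the finite graph of blocks of width at most $w$ and flux $\nu_0$, now of an even length $R=r+O(1)$. By (L2), our vector is a cost function on the edges. The minimal mean cost is attained on a simple closed path, so $r$-minimizers exist.

Let $\Sigma_r$ be the set of bi-infinite paths all of whose edges lie on minimizing closed paths. Every closed path in $\Sigma_r$ is minimizing. Indeed, subtract the minimal mean from the costs, and complete each edge of the path to a closed path of cost zero. The added pieces form a closed path with the opposite cost, and both costs are nonnegative. Clearly $\Sigma_{r+1}\subset\Sigma_r$.

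Let $\pi(r)$ be the least period of an $r$-minimizer. It is nondecreasing in $r$.

**Lemma 3.2.1.** *One has $\pi(r)=e^{o(r)}$.*

*Proof.* We follow the counting argument of [BQ]. Let $N_r(n)$ be the number of blocks of even length $n$ in $\Sigma_r$. Set
$$\eta_r=\lim_n\tfrac1n\log N_r(n)=\inf_n\tfrac1n\log N_r(n),\qquad\eta=\lim_r\eta_r.$$
Since the $\Sigma_r$ decrease, $N:=N_r(R)\le e^{R\eta+o(R)}$.

Join two blocks of length $R$ by an arrow if they occur consecutively in $\Sigma_r$. A closed path of length $g$ in this graph gives an $r$-minimizer of period $gR$. If there is no closed path of length at most $g$, then a path with $g$ vertices has distinct vertices and is determined by their set. Therefore
$$e^{gR\eta}\le N_r(gR)\le\binom Ng\le(eN/g)^g,$$
so $g\le e^{o(R)}$. ∎

**Lemma 3.2.2.** *Let $M$ be an $r$-minimizer, let $j$ be even, and let $y\in\operatorname{Hom}_c(M[j],M[1])$. Then $y$ acts by zero on $\operatorname{Hom}^*(X,M[j])$ for every $X\in\mathcal X_r$.*

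*Proof.* Consider the triangle $M\to N\to M[j]\xrightarrow{y}M[1]$. Both germs of $N$ are isomorphic to those of $M\oplus M[j]$. By Lemma 2.2.2, each of $Q_\pm(N)$ is $\mathbb F\times\mathbb F$ or $\operatorname{Mat}_2(\mathbb F)$.

A primitive idempotent $e\in I(N)$ has total rank $2$. Since $\tau(e)=0$ and $2\nu_0\ne0$, it has rank one at each end. Lifting it by Lemma 1.3.1(iii), we get $N=N_1\oplus N_2$, where the germs of the $N_i$ have local endomorphism rings.

The identity of a germ of $N$ is the sum of a map factoring through $M\to N$ and a map factoring through $N\to M[j]$. Hence, at each end, one of the morphisms $M\to N_i$, $N_i\to M[j]$ is an isomorphism of germs. By Corollary 1.4.2, $N_i$ has a model equal to $M[s_i]$ far to the left and to $M[s_i']$ far to the right, with $s_i,s_i'\in\{0,j\}$. Moreover, $s_1\ne s_2$ and $s'_1\ne s'_2$, unless $M$ and $M[j]$ have isomorphic germs at the corresponding end.

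Write $\gamma^n=(\gamma^n_0,\ldots,\gamma^n_r)$, and let $\mu$ be the mean of $\gamma^n(M)$. Choose a periodic function $\phi$ with $\phi(n+1)-\phi(n)=\gamma^n(M)-\mu$. If $M$ and $M[j]$ have isomorphic germs at either end, then $\phi$ is also $j$-periodic. The vector
$$\epsilon_i=\sum_{a\le n<b}\big(\gamma^n(N_i)-\mu\big)-\phi(b+s_i')+\phi(a+s_i)$$
is independent of $a\ll0$ and $b\gg0$.

Choose even $a,b$ with $b+s_i'\equiv a+s_i$ modulo the period of $M$. Then the part of $N_i$ between $a$ and $b$ closes up to a periodic word of flux $\nu_0$. So $\epsilon_i\ge0$ lexicographically. On the other hand,
$$\epsilon_1+\epsilon_2=\sum_n\big(\gamma^n(N)-\gamma^n(M)-\gamma^n(M[j])\big).$$
All coordinates on the right are nonpositive. The last one is negative if $y$ acts nontrivially for some $X\in\mathcal X_r$. ∎

**Lemma 3.2.3.** *There is a constant $C_0$ with the following property. Let $M\in\Sigma$ be a model, and let $x:M\to M[j]$ be bijective in degrees $[a,b]$, where $j$ is even and $|j|\ge C_0$. Assume $b-a\ge 2C_0$, and set $n_0=a+C_0$. Then there is a minimal word $Z$ of period $|j|$ and flux $\nu_0$ such that, for $0\le r\le b-a-2C_0$,*
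$$\sum_{n\bmod j}\gamma_r^n(Z)=\sum_{n\in J}\gamma_r^n(M).$$
*Here $J=[n_0,n_0+j)$ if $j>0$, and $J=[n_0+j,n_0)$ if $j<0$.*

*Proof.* Suppose $j=-l<0$. Apply Lemma 1.4.1(i) on $[b-2c,b]$. We get a word $U$ that switches from $M$ to $M[j]$, and a morphism $u:U\to M[j]$. This morphism is bijective in degrees $\ge a$ and is the identity to the right of $b$.

Put $U_0=M$. Define $U_{i+1}$ by splicing $U$ on the left with $U_i[j]$ on the right; both equal $M[j]$ on $(b,b-2c+l)$. Then $U_i$ agrees on $(b-l,\,b-2c+il)$ with a fixed $l$-periodic word $Z$. This word has flux $\nu_0$ by (L1).

Continuing $u$ by the identity gives morphisms $U_{i+1}\to U_i[j]$, bijective in degrees $\ge a$. Their composition $U_i\to M[ij]$ is bijective in degrees $\ge a+(i-1)l$. For large $i$ and $n-il\in J$, property (L2) now gives
$$\gamma_r^n(Z)=\gamma_r^n(U_i)=\gamma_r^{n-il}(M).$$
For $j>0$, interchange left and right and switch near $a$. ∎

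### 3.3. Removing the crossings

**Proposition 3.3.1.** *There is a periodic strand $M$ such that $\operatorname{Hom}^*(M,M)=\mathbb F[t^{\pm1}]$, where $t$ has even degree $m>0$, and both maps $\operatorname{Hom}^*(M,M)\to\operatorname{Hom}^*_\pm(M,M)$ are bijective.*

*Proof.* **Step 1.** We find a periodic $M\in\Sigma$ for which $\operatorname{Hom}^*_c(M,M)\to\operatorname{Hom}^*(M,M)$ is zero.

Suppose there is none. By (1.2.2), each periodic $M\in\Sigma$ has finitely supported classes $x:M\to M[j]$ and $y:M[j]\to M[1]$ with $\operatorname{tr}(yx)\ne0$. Interchanging them if necessary, we can take $j$ even.

Cut $x$ at all degrees where it is not bijective, using Lemma 3.1.3, and keep a piece that pairs nontrivially with $y$. Thus we can assume that $x$ is supported on an interval $I$ and is bijective on $I$ except within distance $C$ of its endpoints.

Now let $M$ be an $r$-minimizer, with $r$ large. If $|I|\le r-C$, then Lemma 1.3.3 gives $X\in\mathcal X_r$ on which $y$ acts nontrivially. This contradicts Lemma 3.2.2. So $x$ is bijective on an interval of length at least $r-C$. In particular, no word is an $r$-minimizer for all $r$. Since there are finitely many words of bounded period in $\Sigma$, we get $\pi(r)\to\infty$.

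Take $M$ of period $\pi(r)>4C_0$. Then $j$ is not divisible by $\pi(r)$. Otherwise $x$ would be an endomorphism of a strand that is neither nilpotent nor invertible. If $j$ is within $C_0$ of a multiple of $\pi(r)$, replace $x$ by a composition of a bounded number of its shifts. Using the periodicity of $M$, we can then assume
$$C_0\le j\le\pi(r)-C_0,$$
with $x$ still bijective on an interval of length $r-C$.

Apply Lemma 3.2.3 with $j$ and with $j-\pi(r)$. The two intervals $J$ together form one period of $M$. Hence both resulting words are $(r-C)$-minimizers, and one of them has period at most $\pi(r)/2$. Therefore $\pi(r)\ge2\pi(r-C)$ for all large $r$. This contradicts Lemma 3.2.1.

**Step 2.** Let $M$ be as in Step 1, and let $x:M\to M[j]$ be any morphism.

Suppose $x$ is bijective on a half-line. A limit of its translates is an isomorphism $M\simeq M[j]$. Composing $x$ with the inverse of this isomorphism gives an endomorphism that is not nilpotent. So $x$ is invertible.

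Otherwise, $x$ can be cut arbitrarily far in both directions. So it agrees with a finitely supported cocycle on any given interval. By Step 1, it pairs trivially with $\operatorname{Hom}_c$, and hence $x=0$.

Thus $\operatorname{Hom}^*(M,M)=\mathbb F[t^{\pm1}]$. The degree of $t$ is even because $\nu(M[1])=-\nu(M)$. By (1.2.1) and (1.2.2), the space $\operatorname{Hom}^n_+(M,M)\oplus\operatorname{Hom}^n_-(M,M)$ has dimension $2$ if $m\mid n$ and is zero otherwise. Both germs of $t$ are invertible, which proves the last assertion. ∎

## 4. Arcs

### 4.1. Cutting along a strand

Fix $M$ as in Proposition 3.3.1. The graded $\mathbb F[t^{\pm1}]$-module $\operatorname{Hom}^*(M,A)$ is dual to $H^*(M)$ up to shift, so it has finite positive rank. Define $P$ by the triangle
$$M'\to A\to P\to M'[1],\qquad M'=\operatorname{Hom}^*(M,A)\otimes_{\mathbb F[t^{\pm1}]}M.$$
Let $\mathcal D\subset\mathcal W$ be the thick subcategory generated by $P$. For $L\in\mathcal D$ we have
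$$\operatorname{Hom}^*(M,L)=0,\qquad\operatorname{Hom}^*_c(L,M)=0,\qquad\operatorname{Hom}^*(P,L)=H^*(L).\tag{4.1.1}$$
In particular, each $\operatorname{Hom}^n$ in $\mathcal D$ is finite-dimensional, and the Krull-Schmidt theorem holds in $\mathcal D$.

The germs of $L\in\mathcal D$ are finite sums of shifts of the germs of $M$. So they are described by the graded $\mathbb F[t^{\pm1}]$-modules $G_\pm(L)=\operatorname{Hom}^*_\pm(M,L)$, and germs of morphisms are linear maps between these modules. The trace $\tau_\pm$ is $\pm\nu_0$ times the supertrace.

Set $G=G_+\oplus G_-$, and call the rank of $G(L)$ the *rank* of $L$. Objects of rank zero are perfect. By Lemma 2.2.2(ii), every other indecomposable object has rank $2$ and residue field $\mathbb F$. We call these objects *arcs*.

A morphism in $\mathcal D$ with zero germs is called a *crossing*. Let $\operatorname{Cr}^*(L,L')$ be the space of crossings, and let $\operatorname{cr}(L,L')$ be its total dimension. This space is the image of $\operatorname{Hom}^*_c(L,L')$. So $\operatorname{cr}$ is symmetric, by (1.2.2).

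By (4.1.1), we have $\operatorname{Hom}^*(L,M)=\operatorname{Hom}^*_+(L,M)\oplus\operatorname{Hom}^*_-(L,M)$. Hence there are unique morphisms
$$\operatorname{ev}_\pm:L\to M_\pm(L):=G_\pm(L)\otimes_{\mathbb F[t^{\pm1}]}M$$
whose germ at $\pm\infty$ is the canonical isomorphism and whose other germ is zero.

**Lemma 4.1.1.** *(i) There are natural isomorphisms $\operatorname{Hom}^n_\pm(P,L)\simeq H^n(M_\pm(L))$ under which taking germs becomes $H^n(\operatorname{ev}_\pm)$.*

*(ii) Let $L,L'\in\mathcal D$. For $n\gg0$, the map $\operatorname{Hom}^n(L',L)\to\operatorname{Hom}^n_+(L',L)$ is bijective, and the map to $\operatorname{Hom}^n_-(L',L)$ is zero. For $n\ll0$ the roles of the signs are interchanged. In particular, $\operatorname{cr}(L',L)<\infty$.*

*Proof.* (i) The germs of $P\to M'[1]$ are invertible. So in the sequence
$$\operatorname{Hom}^*(M'[1],M)\to\operatorname{Hom}^*_+(P,M)\oplus\operatorname{Hom}^*_-(P,M)\to H^*(M),$$
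the first term maps isomorphically to each summand. It follows that the sequence is short exact, and that each summand maps isomorphically to $H^*(M)$. Now tensor with $G_\pm(L)$.

(ii) For $L'=P$ this follows from (i). Bijectivity for $n\gg0$ is preserved by cones and summands in $L'$. For the vanishing, choose finitely many morphisms from shifts of $P$ to $L'$ whose germs generate $G_-(L')$. This is possible by (i). Composing with them reduces to the case $L'=P$. ∎

It follows that an arc is not isomorphic to a nonzero shift of itself. Indeed, by (ii), high powers of such an isomorphism and of its inverse would force both $G_+$ and $G_-$ to vanish.

**Lemma 4.1.2.** *Let $E$ be a finite sum of arcs, pairwise non-isomorphic up to shift. Let $r_\pm$ be the rank of $G_\pm(E)$. If $r_\pm>0$, then $G_\pm(E)$ has a homogeneous $\mathbb F$-basis $(v_i)_{i\in\mathbb Z}$, with each $v_i$ belonging to one of the arcs, such that $v_{i+r_\pm}=t^{\pm1}v_i$. These bases can be chosen so that the algebra of germs of elements of $\operatorname{End}^*(E)$ is*
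$$\Lambda=\bigoplus_L\mathbb F\,\mathrm{id}_L\oplus\mathfrak n_+\oplus\mathfrak n_-.$$
*Here $L$ runs over the arcs in $E$, and $\mathfrak n_\pm$ consists of all $\mathbb F[t^{\pm1}]$-linear maps of $G_\pm(E)$ that send each $v_i$ into the span of the $v_j$ with $j>i$.*

*Proof.* By Lemma 4.1.1(ii), the action of $\Lambda$ on $G_+(E)$ vanishes in very negative degrees. So there is a graded $\mathbb F[t]$-lattice $U\subset G_+(E)$ preserved by $\Lambda$. Choose a composition series of $U/tU$ as a graded $\Lambda$-module, and extend it $t$-periodically to a flag in $G_+(E)$.

The shifts of our arcs are pairwise non-isomorphic, and their endomorphism rings are local with residue field $\mathbb F$. Hence the composition factors are one-dimensional, each belongs to one arc, and non-isomorphisms act on them by zero. Choose the $v_i$ adapted to this flag. Do the same for $G_-(E)$, using $t^{-1}$.

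This proves that $\Lambda$ is contained in the stated algebra. Conversely, let $f\in\mathfrak n_+\oplus\mathfrak n_-$ and $g\in\Lambda$ have opposite degrees. Then $gf$ is strictly triangular of degree zero, so $\tau(gf)=0$. By (E), $f\in\Lambda$. ∎

**Lemma 4.1.3.** *Let $N\in\mathcal D$ have rank $4$, and let $G'_\pm\subset G_\pm(N)$ be graded submodules. Then $N=N_1\oplus N_2\oplus X$, where the $N_i$ are arcs, $X$ is perfect, and the projectors onto the $N_i$ preserve $G'_\pm$.*

*Proof.* Start with any decomposition of this form. By Lemma 1.3.1(iii), an endomorphism of $N_1\oplus N_2$ with invertible germs is invertible.

Suppose $N_1\not\simeq N_2$. By Lemma 4.1.2, the automorphisms of $N_1\oplus N_2$ induce all unipotent triangular transformations of the spaces $G^n_\pm(N)$, $n\bmod m$, in bases adapted to the decomposition. This includes the case where $N_2$ is a nonzero shift of $N_1$. Such transformations move any subspace to a coordinate subspace.

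If $N_1\simeq N_2$, then $G(N)=G(N_1)\otimes\mathbb F^2$. Let $v,v'$ generate $G(N_1)$ as in Lemma 4.1.2. Triangular transformations bring $G'_+\oplus G'_-$ to the submodule generated by $v\otimes l$ and $v'\otimes l'$, for subspaces $l,l'\subset\mathbb F^2$. An element of $GL_2(\mathbb F)$ makes both of them coordinate subspaces. ∎

### 4.2. The length of an object

**Lemma 4.2.1.** *For each $R$ there are, up to shift, only finitely many indecomposable $L\in\mathcal D$ with $\operatorname{cr}(P,L)\le R$.*

*Proof.* For perfect $L$ we have $\operatorname{cr}(P,L)=\dim H^*(L)$. By Lemma 1.3.1(ii), the amplitude is then bounded, so there are finitely many models.

Let $L$ be an arc which is not a shift of a summand of $P$. Apply Lemma 4.1.2 to $L$ and the arcs in $P$. The two generators of $G(L)$ give a decomposition $M_+(L)\oplus M_-(L)=M_1\oplus M_2$ into shifts of $M$. By Lemmas 4.1.1(i) and 4.1.2, the map
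$$H^*(L)\to H^*(M_1)\oplus H^*(M_2)$$
has kernel $\operatorname{Cr}^*(P,L)$, and its image has the form $I_1\oplus I_2$.

Suppose $M_i$ comes from $G_+(L)$, and let $a_i$ be the lowest degree of $I_i$. The space $I_i$ is stable under $\operatorname{End}^*(P)$, which induces all endomorphisms of $G_+(P)$ of degree $\ge C$. So $I_i^n=H^n(M_i)$ for $n\ge a_i+C$, with $C$ independent of $L$. If $M_i$ comes from $G_-(L)$, we define $a_i$ as the highest degree, and the same holds with the direction reversed.

Let $S$ be the set of $n$ such that $\operatorname{Cr}^n(P,L)\ne0$ or $|n-a_i|\le C$ for some $i$. Its cardinality is bounded. On each interval disjoint from $S$, the map from $L$ to the sum of a subset of $\{M_1,M_2\}$ is bijective. We claim that $S$ has no gap longer than $c+2$.

Suppose it does. By Lemma 1.3.1(ii), $\nu(L)$ is the sum of the $\nu(M_i)$ over the subset corresponding to the gap. The same holds for the half-line above $S$. Since $\nu(M_i)\ne0$, these subsets cannot differ by exactly one element. So the gap does not separate $a_1$ from $a_2$. By symmetry, assume that both lie below it.

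The fiber $N$ of $\operatorname{ev}_+$ then has no cohomology inside the gap, and it has nonzero finite-dimensional cohomology above the gap. So $N$ has a nonzero perfect summand $X$. By the definition of $\operatorname{ev}_+$, every morphism from $N$ to a shift of $M$ extends to a morphism from $L$ with zero germ at $+\infty$. It is therefore determined by its germ at $-\infty$, where $N\to L$ is a split epimorphism. Hence $\operatorname{Hom}^*(X,M)=0$, and by duality $\operatorname{Hom}^*(M,X)=0$. So the projection $N\to X$ extends to $L$, and $X$ is a summand of $L$. This contradiction proves the claim.

After a shift, $S$ lies in a fixed interval. The width of $L$ is bounded, $\operatorname{ev}_+$ is bijective above this interval, and $\operatorname{ev}_-$ is bijective below it. By Corollary 1.4.2, $L$ has a model belonging to a fixed finite set. ∎

Enumerate the isomorphism classes in $\mathcal D$ as $P=P_0,P_1,\ldots$, and define the *length*
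$$\ell(L)=\big(\operatorname{cr}(P_i,L)\big)_{i\ge0}.$$
It takes values in the lexicographically ordered group $\mathbb Z^{\mathbb N}$. It is nonnegative, additive on direct sums, invariant under shifts, and positive on nonzero perfect objects. By Lemma 4.2.1, the lengths of indecomposable objects form a well-ordered set, and so do the sums of two such lengths.

**Lemma 4.2.2.** *Let $N$ be the cone of a crossing $x:L\to L'$. Then $\operatorname{cr}(K,N)\le\operatorname{cr}(K,L)+\operatorname{cr}(K,L')$ for all $K\in\mathcal D$. If $x\ne0$, then $\ell(N)<\ell(L)+\ell(L')$.*

*Proof.* The map $G(L')\to G(N)$ is injective. So the kernel of $\operatorname{Cr}^*(K,N)\to\operatorname{Cr}^*(K,L[1])$ is $\operatorname{Cr}^*(K,L')/x\operatorname{Hom}^*(K,L)$. This gives the inequality, which is strict for $K=L$ if $x\neq0$. ∎

### 4.3. A generator without crossings

Let $\mathcal D_s$ be the thick subcategory generated by the arcs of length less than $s$. Call an arc $L$ *primitive* if $L\notin\mathcal D_{\ell(L)}$. By induction, $\mathcal D_s$ is generated by the primitive arcs of length less than $s$.

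**Lemma 4.3.1.** *Let $X\in\mathcal D$ be perfect and indecomposable, and let $L$ be an arc with $\operatorname{Hom}^*(X,L)\ne0$. Then $X\in\mathcal D_{\ell(X)+\ell(L)}$.*

*Proof.* We use induction on $s=\ell(X)+\ell(L)$. After a shift, take $0\ne x:X\to L$. Its cone is $L_1\oplus X_1$, where $L_1$ is an arc, $X_1$ is perfect, and $\ell(L_1)+\ell(X_1)<s$.

The component $L_1\to X[1]$ is nonzero. Otherwise $L_1$ would be a summand of $L$, forcing $x=0$. Similarly, $L$ maps nontrivially to each indecomposable summand of $X_1$. By duality, there are nonzero morphisms in the opposite directions too.

If $\ell(L_1)<\ell(L)$, apply the induction hypothesis to $(X,L_1)$. Otherwise $\ell(X_1)<\ell(X)$, so $X_1\in\mathcal D_s$ by induction. Since $L,L_1\in\mathcal D_s$, we get $X\in\mathcal D_s$. ∎

**Proposition 4.3.2.** *If $L$ and $L'$ are primitive arcs, possibly equal, then $\operatorname{cr}(L,L')=0$.*

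*Proof.* Choose a counterexample with $s=\ell(L)\le\ell(L')$ and with $s$ minimal. After a shift, there is a nonzero crossing $x$ and a triangle
$$L\xrightarrow{x}L'\xrightarrow{\alpha}N\xrightarrow{\beta}L[1].$$
By Lemma 4.1.3, we can write $N=N_1\oplus N_2\oplus X$ so that the projectors preserve $G(L')$. We have
$$\ell(N_1)+\ell(N_2)+\ell(X)<s+\ell(L').$$

**Case 1: both $N_i$ have length at least $s$.** Then $\ell(N_i)<\ell(L')$ and $s+\ell(X)<\ell(L')$. Each indecomposable summand of $X$ maps nontrivially to $L[1]$, since it is not a summand of $L'$. By Lemma 4.3.1, $X\in\mathcal D_{\ell(L')}$. So $N$ and $L$ lie in $\mathcal D_{\ell(L')}$, and $L'$ is not primitive.

**Case 2: $\ell(N_1)<s$.** Let $e$ be the projector onto $N_1$. Put $z=\beta e\alpha:L'\to L[1]$. It is a crossing because $e$ preserves $G(L')$.

We claim that $z\ne0$. Otherwise $e\alpha=\alpha f$ for some $f\in\operatorname{End}(L')$. Replacing $f$ by an idempotent power gives $e\alpha=0$ or $(1-e)\alpha=0$. Then $\beta$ embeds a nonzero summand of $N$ as a summand of $L[1]$. So $\beta$ is a split epimorphism, and $x=0$.

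Let $K$ be the cone of $N_1\to L[1]$, and let $K'$ be the cone of $L'\to N_1$. The composition $K[-1]\to N_1\to N$ is killed by $\beta$, so it lifts to $L'$. Hence the composition $K[-1]\to N_1\to K'$ is zero. By the octahedral axiom,
$$\operatorname{Cone}(z)\simeq K\oplus K'.$$

By the minimality of $s$, primitive arcs of length less than $s$ cross neither $L$ nor $L'$. By Lemma 4.2.2, they do not cross $K\oplus K'$. Therefore a perfect summand of $K$ or $K'$ is orthogonal on both sides to $\mathcal D_s$, and in particular to $N_1$. The defining triangles would then make it a summand of $L[1]$ or $L'[1]$. So there are no such summands.

Both $K$ and $K'$ are nonzero, since $N_1$ is shorter than $L$ and $L'$. Their ranks add up to $4$, so both are arcs. Now $L$ lies in the thick subcategory generated by $N_1$ and $K$, and $L'$ lies in the one generated by $N_1$ and $K'$. Since $L$ and $L'$ are primitive, $\ell(K)\ge\ell(L)$ and $\ell(K')\ge\ell(L')$. This contradicts Lemma 4.2.2 applied to $z$. ∎

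By Lemma 4.3.1, we can write $P=P'\oplus P''$, where $P'$ is generated by arcs and $P''$ is perfect and orthogonal to all arcs. Choose a finite sum $E$ of primitive arcs, pairwise non-isomorphic up to shift, whose thick subcategory $\langle E\rangle$ contains $P'$. Then:

- Both $G_\pm(E)$ are nonzero, because both $G_\pm(P)$ are.
- The algebra $\operatorname{End}^*(E)$ is the algebra $\Lambda$ of Lemma 4.1.2, by Proposition 4.3.2.
- There is a number $c'$ such that any composition of $c'$ morphisms in $\langle E\rangle$ that vanish on $\operatorname{Hom}^*(E,-)$ is zero.

For the last point, a sufficiently long such composition vanishes on $\operatorname{Hom}^*(P',-)$. This functor equals $H^*$ on $\langle E\rangle$, so Lemma 1.3.1(i) applies.

### 4.4. Counting degrees

**Theorem 4.4.1.** *Every module of finite width over a good dg algebra has flux zero.*

*Proof.* Otherwise we have the object $E$ constructed above. Write $\mathbf h(B)=\operatorname{Hom}^*(E,B)$, a graded right $\Lambda$-module.

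**Step 1: the ribbon graph.** A *half-edge* is one of the basis vectors $v_i$ of $G_\pm(E)$, taken up to powers of $t$. Each arc in $E$ has two half-edges. Let $L(h)$ be the arc containing $h$, and let $h^-$ be the predecessor of $h$ in the order of the basis.

Let $a_h\in\Lambda$ send $v_{i-1}$ to $v_i$ for $v_i$ in the class $h$, and send the other basis vectors to zero. Let $d(h)$ be its degree. The degrees add up to $m$ over the half-edges of $G_+(E)$, and to $-m$ over those of $G_-(E)$. Thus
$$\sum_hd(h)=0.\tag{4.4.1}$$

Let $\sigma(h)$ be the half-edge of $L(h^-)$ other than $h^-$. The module $S_h=a_h\Lambda$ has the basis $a_h,\ a_ha_{h^-},\ldots$. Multiplication by $a_h$ gives an exact sequence
$$0\to S_{\sigma h}\to\mathbf h(L(\sigma h))\to S_h[d(h)]\to0.$$
A homomorphism $S_g\to S_h$ sends $a_g$ to an element annihilated by $a_{\sigma g}$. In the above basis, such an element has the form $(\theta+s)a_g$, where $s\in S_h$, $\theta\in\mathbb F$, and $\theta=0$ unless $g=h$. Hence:

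**(∗)** A homogeneous homomorphism $S_g\to S_h$ extends to $\mathbf h(L(g))$, unless $g=h$ and its degree is zero.

The map $\sigma$ is a permutation. By (4.4.1), it has an orbit on which the sum of the degrees is nonpositive. Choose $h_0$ in this orbit, and set
$$h_i=\sigma^ih_0,\qquad D_i=d(h_0)+\cdots+d(h_{i-1}),\qquad S_i=S_{h_i}[-D_i].$$
We have exact sequences
$$0\to S_{i+1}\to\mathbf h(L_i)\to S_i\to0,$$
where the $L_i$ are shifts of arcs in $E$. Whenever $h_i=h_0$, we have $D_i\le0$.

**Step 2: an infinite sequence of cones.** For $i\ge1$, we have
$$\operatorname{Ext}^1_\Lambda(S_{i+1}[i],S_0)=0$$
in the category of graded modules. Indeed, by (∗), a map $S_{i+2}[i]\to S_0$ extends to $\mathbf h(L_{i+1})[i]$ unless $h_{i+2}=h_0$ and $D_{i+2}=i$. These two equalities are incompatible.

Let $B_1$ be the cone of $L_1\to L_0$. Then $\mathbf h(B_1)$ is an extension of $S_2[1]$ by $S_0$, and it splits. Suppose inductively that
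$$\mathbf h(B_i)=S_0\oplus S_{i+1}[i].$$
Let $B_{i+1}$ be the cone of the morphism $L_{i+1}[i]\to B_i$ that induces the surjection onto the second summand. Then $\mathbf h(B_{i+1})$ is a split extension of $S_{i+2}[i+1]$ by $S_0$. The map $B_i\to B_{i+1}$ induces the identity on $S_0$ and zero on the other summand.

Each $S_h$ has mean dimension $r_\pm/m$ at one end of the degree axis and vanishes at the other. By Lemma 4.1.1(ii), $B_i$ therefore has rank $2$. It has no perfect summand, because $\mathbf h(B_i)$ has no nonzero finite-dimensional submodule. So $B_i$ is an arc.

**Step 3: the contradiction.** Put $n=2c'+1$, and let $Z_i$ be the cone of $B_i\to B_{n+i}$. Complete the evident commutative squares to morphisms $Z_i\to Z_{i+1}$. The module $\mathbf h(Z_i)$ is an extension of the shifted kernel of $\mathbf h(B_i)\to\mathbf h(B_{n+i})$ by its cokernel. Our morphisms induce zero on both of these. So the composition of two consecutive ones is killed by $\mathbf h$, and $Z_1\to Z_n$ is zero.

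It follows that $B_{n+1}\to B_{2n}$ factors as $B_{n+1}\xrightarrow{g}B_n\to B_{2n}$. Consider the endomorphism
$$B_n\to B_{n+1}\xrightarrow{g}B_n.$$
It induces the identity on the quotient $S_0$ of $\mathbf h(B_n)$, so it is not nilpotent. It kills the other summand, so it is not invertible. This is impossible for an arc. ∎

## 5. Proofs of the main results

### 5.1. Proof of Theorem B

Theorem 4.4.1 applies over every finite extension of $\mathbb F$. Over a suitable extension, an endomorphism $g$ of $M\in\mathcal W$ is a linear combination of idempotents plus a nilpotent element. Hence $\tau_+(g)=0$, by Theorem 4.4.1 and Proposition 2.1.1. By (1.2.2), $\partial_+(\mathrm{id}_M)=0$.

Apply Lemma 1.3.2 to all words of a given width. We see that the identity can be cut at every position, with a uniform margin. So for any finite interval, $M$ has a finitely supported endomorphism that is the identity on cohomology in that interval. An idempotent power of it splits off a perfect summand containing all of this cohomology.

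Repeat with the complement and with larger and larger intervals. The sum of the resulting perfect modules maps isomorphically to $M$. ∎

### 5.2. Construction of a 1-pair

Let $A$ be good, let $\kappa=\overline{\mathbb F}$, and let $\mathcal T=\operatorname{Perf}(A\otimes\kappa)$. All modules of finite width constructed below are defined over finite subfields of $\kappa$, so Theorem B applies to them. Write $e(X)=\dim\operatorname{Hom}^*(X,X)$.

**Lemma 5.2.1.** *If $X\in\mathcal T$ is nonzero and not 1-spherical, then there is a nonzero $X'\in\mathcal T$ with $e(X')<e(X)$. If $\dim\operatorname{Hom}^*(F,X)=1$ for some $F\in\mathcal T$, then we can also arrange that $\dim\operatorname{Hom}^*(F,X')=1$.*

*Proof.* If $X$ is decomposable, take a summand. Otherwise, let $-a\le0$ be the lowest degree of $\operatorname{Hom}^*(X,X)$. Choose $y\ne0$ of degree $-a$ with $y^2=0$. This is automatic for $a>0$. For $a=0$ it is possible because $\operatorname{End}(X)$ is local and larger than $\kappa$.

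The higher obstructions to an action of $\Gamma=\kappa[y]/(y^2)$ on $X$ have degrees $2-i(a+1)$ for $i\ge3$. These are less than $-a$, so the action exists. Set $Y_0=\kappa\otimes^L_\Gamma X$. There is a triangle
$$Y_0[a]\to X\to Y_0\xrightarrow{u}Y_0[a+1].\tag{5.2.1}$$
Let $Y$ be the homotopy limit of $\cdots\to Y_0[-a-1]\to Y_0$. This system stabilizes in each degree. The module $Y$ has finite width, satisfies $Y\simeq Y[a+1]$, and has the same cohomology as $Y_0$ in very negative degrees. By Theorem B and the uniqueness of decompositions,
$$Y\simeq\bigoplus_{i\in\mathbb Z}X'[i(a+1)]$$
for a perfect module $X'$.

For $Z\in\mathcal T$, the space $\operatorname{Hom}^*(Z,Y)$ is the cohomology of a periodic complex $\operatorname{Hom}^*(Z,X)[u^{\pm1}]$, whose differential is $yu$ plus higher powers of $u$. Counting over one period, we get
$$\dim\operatorname{Hom}^*(Z,X')\le\dim\operatorname{Hom}^*(Z,X).$$
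The two sides have the same parity, and the inequality is strict for $Z=X$. Using Serre duality,
$$e(X')\le\dim\operatorname{Hom}^*(X',X)=\dim\operatorname{Hom}^*(X,X')<e(X).$$
If $\dim\operatorname{Hom}^*(F,X)=1$, then parity gives the same for $X'$. So it only remains to prove the first assertion when $X'=0$.

In that case $Y_0$ is perfect and nonzero. Let $-b\le0$ be the lowest degree of $\operatorname{Hom}^*(Y_0,Y_0)$. The long exact sequences of (5.2.1) show that composition with its first two arrows gives an injection
$$\operatorname{Hom}^{-b}(Y_0,Y_0)\hookrightarrow\operatorname{Hom}^{-b-a}(X,X).$$
So $b=0$. If $a>0$, then $u=0$ by Serre duality, and $X$ decomposes. Hence $a=0$. The image of our injection has square zero, so it misses $\mathrm{id}_X$. Therefore $e(Y_0)<e(X)$, and we can take $Y_0$ in place of $X'$. ∎

In particular, $\mathcal T$ contains a 1-spherical object $F$.

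**Lemma 5.2.2.** *There is $X\in\mathcal T$ with $\dim\operatorname{Hom}^*(F,X)=1$.*

*Proof.* **Step 1.** Set $O=\kappa[[s]]$ and $\mathbb K=\kappa((s))$. The algebra $R\operatorname{Hom}(F,F)$ is formal for degree reasons. So $\langle F\rangle$ is equivalent to the category of perfect torsion complexes over $O$. Let $F_\infty$ be the ind-object corresponding to $\mathbb K/O$, and set
$$\Psi(X)=R\operatorname{Hom}(F_\infty,X),\qquad\Psi_{\mathbb K}(X)=H^*\Psi(X)[s^{-1}].$$

The $O$-complex $\Psi(X)$ is derived complete, and its reduction modulo $s$ is $R\operatorname{Hom}(F,X)$. So it is perfect for $X\in\mathcal T$. The functor $\Psi$ is bijective on morphisms from $F$, and hence, by Serre duality, on morphisms to $F$.

Also, $\Psi_{\mathbb K}(A)\ne0$. Otherwise a power of $s$ would kill $H^*(F_\infty)$, whose dual is $H^*\Psi(A)$ up to shift. By the argument of Lemma 1.3.1(i), $s$ would then be nilpotent in $\operatorname{End}(F_\infty)=O$.

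Since $\Psi$ is bijective on morphisms to and from $F$, the square
$$\begin{array}{ccc}
R\operatorname{End}_{\mathcal T}(X)&\longrightarrow&R\operatorname{End}_{\mathcal T/\langle F\rangle}(X)\\
\downarrow&&\downarrow\\
R\operatorname{End}_O(\Psi X)&\longrightarrow&\operatorname{End}_{\mathbb K}(\Psi_{\mathbb K}X)
\end{array}$$
is homotopy cartesian. Let $\mathcal A_X\subset\operatorname{End}^*_{\mathbb K}(\Psi_{\mathbb K}X)$ be the image of the cohomology of the upper right term. Since $\mathcal T$ is proper, $\mathcal A_X$ meets an $O$-lattice in a finite-dimensional space, and their sum has finite codimension. In particular, $\mathcal A_X$ spans the matrix algebra over $\mathbb K$.

**Step 2.** Take $X=A$, and filter $\mathcal A=\mathcal A_A$ by the order of the pole. In high degrees, the associated graded algebra agrees with a polynomial algebra over a matrix ring. So $\mathcal A$ is finitely generated and has GK-dimension one. It is prime because it spans a matrix algebra.

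As in [P, Sec. 3.1], the theorem of Small and Warfield [SW] shows that $\mathcal A$ is finite over its center. The center lies in $\mathbb K$, and its fraction field is the function field of a curve over $\kappa$. By Tsen's theorem, the central localization of $\mathcal A$ is a matrix algebra. Its extension of scalars to $\mathbb K$ is $\operatorname{End}^*_{\mathbb K}(\Psi_{\mathbb K}A)$, and its grading comes from a grading on column vectors.

Hence $\mathcal A$ contains an element of degree zero and corank one. Represent it by a roof in $\mathcal T$ and take the cone. After a shift we obtain $X_1\in\mathcal T$ with
$$\Psi_{\mathbb K}(X_1)=\mathbb K\oplus\mathbb K[1].$$

**Step 3.** By Step 1, $\mathcal A_{X_1}$ has nonzero elements of degrees $1$ and $-1$. Choose a common denominator $\tilde X_1\to X_1$ for them, with cone in $\langle F\rangle$. Together they define a morphism
$$\bigoplus_{i\ge0}\tilde X_1[2i]\longrightarrow\bigoplus_{i\ge0}X_1[2i+1].$$
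Its cone $Z$ has finite width. These sums are also products, so they commute with $\Psi$. After inverting $s$, our morphism becomes surjective with one-dimensional kernel. Thus $\dim\Psi_{\mathbb K}(Z)=1$.

By Theorem B, $Z$ is a sum of perfect modules, and this sum is again a product. Each $H^n\Psi(Z)$ is finitely generated over $O$. So one of the summands, say $X_2$, has $\dim\Psi_{\mathbb K}(X_2)=1$.

The torsion summand of $\Psi(X_2)$ comes from a morphism to $X_2$ from an object of $\langle F\rangle$. Let $X$ be its cone. Then $\Psi(X)$ is a shift of $O$, as required. ∎

By Lemmas 5.2.1 and 5.2.2, we can choose $X$ to be 1-spherical. After a shift, $(X,F)$ is a 1-pair.

We now use the theorem of Lekili and Perutz [LP, Introduction]. It says that, over a field or over a normal Noetherian domain of characteristic zero, a 1-pair with a Calabi-Yau structure is quasi-equivalent to the pair $(\mathcal O,\mathcal O_\infty)$ on a Weierstrass cubic. This pair split generates the perfect complexes on the cubic.

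**Lemma 5.2.3.** *If $E$ is a Weierstrass cubic over $\kappa$ and $\operatorname{Perf}(E)$ embeds into $\mathcal T$, then $E$ is smooth.*

*Proof.* The embedding extends to a fully faithful functor $D_{qc}(E)\to D(A\otimes\kappa)$ that preserves direct sums. Suppose $E$ is singular. It then has an equation $y^2=x^3+bx^2$, with singular point $q$ at the origin.

The affine Cartier divisor $D=\{x=0\}$ has $\mathcal O_D=\kappa[y]/(y^2)$. The resolution
$$\cdots\xrightarrow{y}\mathcal O_D\xrightarrow{y}\mathcal O_D\to\mathcal O_q$$
shows that the image of $\mathcal O_q$ has finite width. This image is indecomposable, so it is perfect by Theorem B. Hence $\mathcal O_q$ is compact in $D_{qc}(E)$. This is false at a singular point. ∎

### 5.3. Proof of Theorem A and Corollary C

By [BGW, Thm. 1.1(ii) and Cor. 2.7], $HH_i(A)=0$ for $|i|>1$, and $HH^0(A)$ is a product of copies of $k$. Its idempotents decompose the category. So we can assume that $HH^0(A)=k$. Then $HH_{\pm1}(A)$ are one-dimensional.

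By [T], $A$ is obtained from a smooth proper dg algebra $A_R$ over a finitely generated subring $R\subset k$. After enlarging and localizing $R$, we can assume that $R$ is smooth over $\mathbb Z[1/6]$, that the Calabi-Yau structure is defined over $R$, and that the modules $HH_i(A_R/R)$ are free.

The Hodge-to-de Rham spectral sequence degenerates in characteristic zero [Ka]. Since its terms are free, it degenerates over $R$, and hence after any base change.

Choose a closed point of $\operatorname{Spec}R$, with residue field $\mathbb F$. By smoothness it lifts to a $W(\mathbb F)$-point. By [PV, Thm. 1], $TP(A_{\mathbb F})$ is the $p$-completed periodic cyclic homology of the resulting lift. So condition (c) holds, and $A_{\mathbb F}$ is good. By Section 5.2, there is a 1-pair over $\kappa=\overline{\mathbb F}$.

The stack of perfect $A_R$-modules is locally geometric and locally of finite presentation over $R$, with tangent complex $R\operatorname{Hom}(X,X)[1]$ at $X$; see [TV]. So it is smooth over $R$ at 1-spherical objects. Our pair therefore extends over an étale $R$-algebra $R'$ having a $\kappa$-point over the chosen one. Shrinking $\operatorname{Spec}R'$, we can assume that $R'$ is a domain and that the extension is a 1-pair over $R'$.

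By [LP], this pair comes from a Weierstrass cubic over $R'$. Its fiber over $\kappa$ is smooth by Lemma 5.2.3, so its discriminant is nonzero. Extend $R\subset k$ to an embedding $R'\subset k$. We obtain an elliptic curve $E$ over $k$ and a full embedding
$$D^b(E)\subset\operatorname{Perf}(A).$$

This subcategory is admissible because it is smooth and proper. Its left and right orthogonals coincide, since the Serre functor of $\operatorname{Perf}(A)$ is a shift. So it is a direct factor. As $HH^0(A)=k$, it is the whole category.

This proves Theorem A and the first assertion of Corollary C. The second assertion follows because an admissible subcategory of the derived category of a smooth projective variety is smooth and proper. ∎
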